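\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmm}{Main Theorem}
\newtheorem*{thma}{Regular Class Theorem}
\newtheorem*{thmb}{Singular Class Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dv}{\operatorname{div}}

\title[Singular Hyperbolicity for Dissipative Flows]{Density of Singular Hyperbolicity for Dissipative Three-Dimensional Flows}
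\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that singular hyperbolicity is $C^1$-open and dense among volume contracting flows in dimension three. Generically, such a flow has finitely many chain recurrence classes, and each of them is either hyperbolic or a Lorenz-like attractor. We begin by replacing the tangencies between stable and unstable directions with small corners, which yields a uniformly hyperbolic Lipschitz system. Then we move the corners off the recurrent set, using estimates along individual orbits. Finally, we show that a separatrix of a singularity can be trapped whenever its class is not dominated. Only this last step involves the divergence, and only through its sign at the singularity.
\end{abstract}

\tableofcontents

\section{Introduction}

In the 1960's, Smale proposed uniform hyperbolicity as a model for typical dynamical systems \cite{Sm}. Two obstructions were soon found for flows in dimension three. Homoclinic tangencies persist in the $C^2$-topology \cite{N}, and Lorenz attractors persist even in the $C^1$-topology \cite{GW}. The second one is accounted for by the notion of singular hyperbolicity \cite{MPP}. It has been conjectured that in the $C^1$-topology there is no other obstruction, that is, that singular hyperbolic vector fields are dense (see \cite{CY}). In this paper, we prove this for dissipative flows.

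Let $M$ be a closed $3$-manifold. A compact invariant set of a vector field $X$ is {\it singular hyperbolic} if its singularities are hyperbolic and if, for $X$ or for $-X$, the tangent flow has a dominated splitting $E^s\oplus E^{cu}$, where the line bundle $E^s$ is uniformly contracted and area in $E^{cu}$ is uniformly expanded. Hyperbolic sets, including sinks, sources and hyperbolic singularities, also count as singular hyperbolic. A vector field is singular hyperbolic if its chain recurrent set is a finite disjoint union of such sets. This is a $C^1$-open condition. A property is {\it generic} if it holds on a residual set of $C^1$ vector fields.

\begin{thmm}
Let $\Omega\subset M$ be a compact region with smooth boundary. Consider the $C^1$ vector fields which point into $\Omega$ along $\partial \Omega$ and have negative divergence on $\Omega$. Those which are singular hyperbolic in $\Omega$ form an open and dense subset. Generically, $\Omega$ contains finitely many chain recurrence classes, and each of them is hyperbolic or is a singular hyperbolic attractor.
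\end{thmm}

In particular, spiral attractors, contracting Lorenz attractors, H\'enon-like attractors and infinitely many sinks are all absent from generic dissipative flows. The theorem follows from two results that do not assume global dissipation. We call a hyperbolic singularity $\sigma$ {\it favorable} if
$$
\dim W^u(\sigma)=1 \ \text{ and }\ \dv X(\sigma)<0,
\qquad\text{or}\qquad
\dim W^s(\sigma)=1 \ \text{ and }\ \dv X(\sigma)>0 .
$$

\begin{thma}
For a generic vector field on $M$, every chain recurrence class without singularities is hyperbolic.
\end{thma}

\begin{thmb}
For a generic vector field on $M$, every chain recurrence class which contains a favorable singularity is singular hyperbolic.
\end{thmb}

\begin{rem}
It follows that hyperbolicity is dense among nonsingular vector fields on $M$. We do not obtain the full conjecture. The one case left open is that of a nontrivial class which contains singularities, none of them favorable.
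\end{rem}

The closest earlier results are dichotomies. Pujals and Sambarino proved that surface diffeomorphisms are approximated by hyperbolic ones or by ones with a tangency \cite{PS}. This was extended to flows by Arroyo and Rodriguez Hertz \cite{ARH}, and to singular hyperbolicity by Crovisier and Yang \cite{CY}. We use the last two results. Moreira showed that regular Cantor sets have no $C^1$-stable intersections \cite{Mo}, which removes the tangencies of a given horseshoe. This was applied to a model of H\'enon maps in \cite{MMP}. The remaining difficulty is that tangencies can be recurrent and can involve orbits with no uniform hyperbolicity.

Crovisier, Lyubich, Pujals and Yang \cite{CLPY} study such {\it critical orbits} by a version of Pesin theory for individual orbits, in which regularity is a hypothesis (see also \cite{CP}). Our approach is to force regularity by leaving the smooth category for a while. A $C^1$-small perturbation cannot remove a fold, but a Lipschitz-small one can replace it by a zigzag whose slopes avoid zero. This makes all orbits uniformly hyperbolic, as in a Lozi map (Section~\ref{sec.tang}). After creating finitely many sinks and sources (Section~\ref{sec.arcs}), we move the corners of the zigzag into their basins (Section~\ref{sec.corner}), where they can be smoothed. Singularities are treated in Section~\ref{sec.sing}.

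Several ingredients adapt known ideas. The markers are a variant of the towers of \cite{BC}. Their use to make a cocycle hyperbolic recalls \cite{ABD} and the avalanche principle \cite{GS}. The sinks come from Smale's ``derived from Anosov'' construction \cite{Sm}. Enlarging gaps along a long non-recurrent piece of orbit is the idea of \cite{Mo}. Section~\ref{sec.sing} uses the return maps of Shilnikov loops \cite{Sh} and of inclination flips \cite{HKK}.

\section{Kicked Flows}\label{sec.kick}

In this section we introduce the class of Lipschitz systems that we work with, and reduce the Regular Class Theorem to three propositions about them.

Fix a vector field $X_0$. Let $W^+$ and $W^-$ be open sets with smooth boundaries, such that $X_0$ points into $W^+$ and out of $W^-$. Suppose that
$$
V:=M\setminus (W^+\cup W^-)
$$
contains no singularity. Let $K$ be the set of points whose orbit stays in $V$.

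\begin{thm}\label{local}
The field $X_0$ is a $C^1$-limit of vector fields whose chain recurrent set in $V$ is hyperbolic.
\end{thm}

The conclusion is an open condition. By Conley's theorem, every class without singularities lies in such a set $V$, and the pair $W^\pm$ can be chosen from a fixed countable family. Hence Theorem~\ref{local} implies the Regular Class Theorem.

During the proof we enlarge $W^\pm$ by trapping neighborhoods of finitely many attractors and repellers, each of which is hyperbolic or is a normally hyperbolic torus. We say that these are {\it discarded}. The letters $V$ and $K$ always refer to the current sets. By flowing $W^+$ backward and $W^-$ forward, we can make $V$ an arbitrarily small neighborhood of $K$.

\subsection{Kicks}

Choose a finite union $\cS$ of disjoint discs transverse to $X_0$, and a union $\cS'$ of smaller closed discs inside them. We require that every orbit segment of duration $1$ near $V$ meets the interior of $\cS'$. We identify $T\cS$ with the normal bundle of the flow, and choose the metric so that it is Euclidean on $\cS$. The linear Poincar\'e flow on the normal bundle is denoted by $\Psi^t$.

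A {\it kick} is a homeomorphism $P$ of $\cS$, Lipschitz-close to the identity and supported in a fixed small neighborhood of $\cS'$. The {\it kicked flow} follows a smooth field $X$ close to $X_0$, and jumps by $P$ at every crossing of $\cS$. Spreading the jump along a short flow box turns it into the flow of a Lipschitz vector field, and we use this model whenever continuity in time matters. If $P$ is smooth, $\epsilon$-close to $\id$ in the $C^1$-topology, and sufficiently $C^0$-close to $\id$, then this field is $C\epsilon$-close to $X$, where $C$ depends only on $X_0$ and $\cS$. All our kicks can be taken as $C^0$-close to $\id$ as we like.

Arcs transverse to the flow are moved by holonomy. Distances to subsets of $\cS$ are measured at crossings. An {\it $m$-chain} is an orbit which is allowed an additional jump of size at most $m$ at each crossing.

Our kicks are piecewise smooth. This means that there is a finite graph $\Sigma\subset \cS$, with smooth {\it edges} that meet transversally at {\it vertices}, such that $P$ is smooth up to the boundary on each component of $\cS\setminus\Sigma$. The graph is always disjoint from the discarded sets. At a point of $\Sigma$ the derivative $DP$ has finitely many limit values, called {\it branches}. A {\it lifted orbit} is an orbit together with a choice of branch at each crossing. Every segment of it has a well-defined derivative on the normal bundle.

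\begin{defn}
A kicked flow is {\it piecewise hyperbolic} if the following hold.
\begin{itemize}
\item[(H)] There exist $c>0$ and $\lambda>1$ such that the derivative $L$ along any lifted orbit segment in $K$ of duration $t$ satisfies $\|L\|,\|L^{-1}\|\geq c\lambda^t$.
\end{itemize}
By \cite{BG}, this is equivalent to the existence of a continuous, uniformly hyperbolic splitting $E^u\oplus E^s$ over the compact space of lifted orbits in $K$. The line $E^u$ depends only on the past, and $E^s$ only on the future.
\begin{itemize}
\item[(T)] At a point of $\Sigma\cap K$, each edge is transverse to $E^u$ before the kick, and its image is transverse to $E^s$ after the kick, for all lifts.
\item[(G)] Every orbit has at most two crossings in $\Sigma$. For each $t$, only finitely many orbit segments of duration at most $t$ join $\Sigma$ to $\Sigma$.
\end{itemize}
\end{defn}

These conditions are symmetric under time reversal. Condition (G) holds after a generic smooth perturbation of $X$. Indeed, fix the branches. Meeting three edges, or closing up and meeting one edge, amounts to three equations on a point of $\cS$, and meeting two edges amounts to two. These equations are submersive, since $X$ can be perturbed between the crossings, so the transversality theorem applies.

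A closed orbit in $K$ is {\it regular} if it avoids $\Sigma$. We will use two further conditions.
\begin{itemize}
\item[(S)] There is an open set $O\subset\cS$ with two properties. First, along every lifted orbit in $K$ through $O$, the angle between $E^u$ and $E^s$ is somewhere less than $20\epsilon$. Second, if $p$ is a regular closed orbit and $W^u(p)\subset K\setminus O$, then the closure of $W^u(p)$ avoids $\Sigma$, and the same holds for $W^s(p)$.
\item[(E)] No regular closed orbit has its stable or its unstable manifold contained in $K$.
\end{itemize}

\begin{prop}[Removing tangencies]\label{tang}
For every small $\epsilon>0$, there is a piecewise hyperbolic kicked flow satisfying {\rm (S)}, with $X$ $\epsilon$-close to $X_0$ and all branches of $DP$ $2\epsilon$-close to the identity.
\end{prop}

\begin{prop}[Opening gaps]\label{gaps}
By composing $P$ with diffeomorphisms that are $C\epsilon$-close to $\id$, and perturbing $X$ arbitrarily little, this flow can be changed to a piecewise hyperbolic one satisfying {\rm (E)}. The constant $C$ does not depend on $\epsilon$.
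\end{prop}

\begin{prop}[Removing corners]\label{corner}
If a piecewise hyperbolic kicked flow satisfies {\rm (E)}, then $P$ can be composed with a diffeomorphism arbitrarily $C^1$-close to $\id$ so that $K\cap\Sigma=\varnothing$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{local}]
Apply the three propositions. Condition (H) survives the last one. Now mollify $P$ in a small neighborhood of $\Sigma$. The set $K$ depends upper semicontinuously on the flow, so it does not change, and neither do the discarded sets. We obtain a $C^1$ vector field, $C\epsilon$-close to $X_0$, whose chain recurrent set in the original $V$ lies in a union of hyperbolic sets and finitely many normally hyperbolic tori. A last small perturbation makes the flow on these tori Morse--Smale, by Peixoto's theorem.
\end{proof}

\section{Removing the Tangencies}\label{sec.tang}

In this section we prove Proposition~\ref{tang}. We cut every orbit into blocks along which the derivative has large distortion. Wherever two consecutive blocks might cancel each other, we insert a zigzag.

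Take $X$ smooth and Kupka--Smale. Let $K_*$ be the set of points of $K$ which do not lie in the basin of a sink, a source, or a normally hyperbolic torus carrying an irrational flow. It is compact and invariant, and its closed orbits are saddles. The normal Lyapunov exponents of an ergodic measure on $K_*$ satisfy $\lambda^-\leq 0\leq\lambda^+$. By discarding finitely many attractors and repellers, we can bring $V$ arbitrarily close to $K_*$. Denote
$$
A^t:=|\det\Psi^t|^{-1/2}\,\Psi^t .
$$

\subsection{Markers}

For an orbit segment $I$, let $d(I)$ be either its duration, or the logarithm of the norm of $A$ along it. In both cases $d$ satisfies the triangle inequality along each orbit. Given a set $U$, a segment is {\it free} if it has no interior point in $U$.

\begin{lem}[Markers]\label{marker}
Let $b$ be an upper bound for $d$ on segments of duration at most $1$. Suppose that every forward orbit in $K_*$ has an initial segment with $d>200b$. Then there is a finite union $U\subset\cS'$ of arbitrarily small open discs, with disjoint closures, such that:
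\begin{enumerate}[(a)]
\item every orbit meets $\partial U$ at most twice;
\item every sufficiently long free segment in $K_*$ stays in a small neighborhood of one of finitely many saddle orbits, where $\Psi^t$ is uniformly hyperbolic;
\item every free segment in $K_*$ joining $\overline U$ to $\overline U$ has $d>b$.
\end{enumerate}
\end{lem}

\begin{proof}
By compactness, the initial segments can be chosen with duration less than some $N$. Let $N_1$ be a small closed neighborhood of the closed orbits in $K_*$ with period at most $4N+10$, containing no other closed orbit. Let $N_0$ be a smaller open neighborhood whose points stay in $N_1$ for time $4N+10$ in both directions. Set $Z:=(K_*\cap \cS')\setminus N_0$.

We will arrange that each point of $Z$ reaches $U$ in time less than $N$. Then a free segment longer than $N+3$ has a crossing in $N_0$ in each unit of time, except near its end. So it lies in $N_1$, even after being extended by $2N$ at both ends. This gives (b), and it gives (c) for segments longer than some $T_0$. It remains to obtain (c) for the compact family $\cB$ of segments in $K_*$ which either have duration at most $N+3$, or have duration at most $T_0$ and have their extension in $N_1$.

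Cover $Z$ by finitely many small closed discs $D\subset \cS$. For each of them, choose holonomies $\Pi_1,\dots,\Pi_{40}$ from $D$ into the interior of $\cS'$, with times in $(0,N)$, such that the segment between any two of the points $\Pi_i(x)$ has $d>2b$. For instance, let $\Pi_i$ correspond to the first crossing at which $d\geq 4ib$. No point of $Z$ lies on a closed orbit of period at most $4N+10$, or on one contained in $N_1$. Hence, if $D$ is small, any segment in $\cB$ from $\Pi_i(D)$ to $\Pi_j(D)$ is the segment from $\Pi_i(x)$ to $\Pi_j(x)$ for some $x\in D$.

We treat the discs $D$ one at a time, starting from $U=\varnothing$. Suppose that $U$ satisfies (a), and satisfies (c) for segments in $\cB$. Let $Y$ be the compact set of points in $Z\cap D$ which do not reach $U$ in time less than $N$. For $x\in Y$, at most four visits to $\overline U$ can be joined to a point $\Pi_i(x)$ by a free segment: two visits to $\partial U$, the last visit to $U$ before $x$, and the first one after $x$. Each of these is within $d$-distance $b$ of at most one point $\Pi_i(x)$. This leaves $36$ admissible indices. For segments in $\cB$, they remain admissible near $x$, because $U$ is open.

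Cover $Y$ by tiny round discs $D'$ of equal radius, such that the closure of each meets at most $30$ of the other closures. Give each $D'$ an admissible index $i$, using distinct indices when closures meet. Add the sets $\Pi_i(D')$ to $U$. Then (c) holds for segments in $\cB$, and by compactness it still holds after enlarging $U$ slightly. A generic such enlargement satisfies (a), by transversality and because there are only countably many closed orbits.
\end{proof}

\begin{lem}[Distortion]\label{distort}
For any $B'>1$, the field $X$ can be $C^1$-approximated by a smooth Kupka--Smale field such that every forward orbit in $K_*$ satisfies $\|A^t\|>B'$ for some $t$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{marker} with $d$ equal to the duration and with $b$ large. For each disc $D$ of $U$, a small neighborhood of $K_*\cap \overline D$ is the base of a tube of duration $b$, and these tubes are disjoint. The discs are small, so $A^t$ is almost constant on each base. If $\|A^t\|>B'^2$ at some time in the tube, do nothing.

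Otherwise $\|A^t\|\leq 2B'^2$ along the tube. Consider the diffeomorphisms
$$
h_i(x,y):=\big(x,\ y+r\alpha_i\,\chi(x,y)\sin(x/r+\beta)\big)
$$
of the base. Here $\chi$ is a cut-off equal to $1$ near $K_*\cap \overline D$, and $\alpha_i$ goes slowly from $0$ to $100B'^4$ and back to $0$, first with $\beta=0$ and then with $\beta=\pi/2$. Transport $h_{i+1}\circ h_i^{-1}$ by holonomy to the $i$th crossing of $\cS'$, and use it there as a kick. If $b$ is large and $r$ is small, these kicks are $C^1$-close to $\id$. The new flow is smoothly orbit equivalent to the old one, since the last $h_i$ is the identity. At each point of $K_*\cap \overline D$, some $Dh_i$ has norm at least $50B'^4$, so the new cocycle has norm greater than $B'^2$ somewhere in the tube.

Every forward orbit in $K_*$ either converges to a saddle or passes through a tube. So it contains a segment with norm greater than $B'^2$. One of the two initial segments ending at its endpoints has norm greater than $B'$.
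\end{proof}

\subsection{Construction of the zigzag}

Let $\theta:=\kappa_0\epsilon$, where $\kappa_0>0$ is a small absolute constant determined below. Set
$$
\theta_0:=\theta^2/1000\qquad\text{and}\qquad B:=\theta_0^{-4}.
$$
For a matrix $L$ with $|\det L|=1$ and $\|L\|\geq B$, let $s(L)$ be its most contracted direction, and let $u(L)$ be the image of its most expanded direction. We represent directions by unit vectors. The singular value decomposition shows that if $|v\wedge s(L)|\geq\theta_0/4$, then
\begin{equation}\label{eq.aval}
|Lv|\geq \|L\|\,|v\wedge s(L)|\geq\|L\|^{1/2}
\qquad\text{and}\qquad
\measuredangle(Lv,u(L))<\theta_0^2 .
\end{equation}
The same holds for $L^{-1}$, with $u$ and $s$ exchanged.

By Lemma~\ref{distort}, we can apply Lemma~\ref{marker} with $d=\log\|A\|$ and $b=\log B$. By (b), there exists $T$ with the following property. Along free segments of duration at least $T$, the norm of $A$ is greater than $B$ and is exponentially large in the duration. Moreover, $s(A)$ changes by less than $\theta_0/10$ when such a segment is extended freely into the future, and so does $u(A)$ when it is extended into the past.

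Bring $V$ very close to $K_*$, and then take $r>0$ very small. Choose a maximal $r$-separated subset of $\cS$. Call one of its points $a$ a {\it center} if it is within $r$ of $U$ and lies in a small neighborhood of $V$ that avoids the discarded sets.

Follow the forward orbit of a center $a$, and record the crossings within $\sqrt r$ of $\overline U$. Stop at the first crossing that lies in $U$ at distance more than $\sqrt r$ from $\partial U$. Stop also if time $T$ has passed since the last record (or since the start), and in that case record the current time. By (a), at most three times $t$ are recorded. By (b) and (c), each of them has $\|A^t(a)\|>B$. The directions $s(A^t(a))$ form the {\it forward list} of $a$. The {\it backward list}, made of directions $u$, is defined symmetrically. The center is {\it active} if $|u\wedge s|\leq\theta_0$ for some $u$ and $s$ from these two lists.

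To each active center attach a pyramid
$$
p_a:=\max\big(0,\ 2r-\max(|\xi_1|,|\xi_2|)\big),
$$
where $(\xi_1,\xi_2)$ are orthonormal coordinates centered at $a$. Each pyramid overlaps boundedly many others. So the coordinates can be chosen successively in such a way that the edges of $p_a$ make an angle at least $\kappa_1$ with the directions in the lists of $a$, and with the edges of the pyramids it overlaps. Here $\kappa_1>0$ is an absolute constant. Define
$$
P:=\id+\sum_a p_a w_a,\qquad O:=\bigcup_a\{p_a>0\},
$$
and let $\Sigma$ be the union of the edges. The vectors $w_a$ are chosen successively, in a ball of radius comparable to $\epsilon$, so that $\|DP-I\|\leq\epsilon$ and the following holds. If $a$ is the last center with $p_a(x)>0$, then
\begin{equation}\label{eq.rot}
|D_xP\,v\wedge v'|\geq\theta
\qquad\text{for all $v,v'$ in the lists of $a$ (possibly equal).}
\end{equation}
To see that this is possible, note that the left side is the absolute value of an affine function of $w_a$, with linear part $dp_a(v)\,w_a\wedge v'$ and $|dp_a(v)|\geq\sin\kappa_1$. So each of the boundedly many conditions excludes a strip of width $O(\theta)$. This determines $\kappa_0$.

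Finally, perturb $X$ by a generic smooth perturbation, much smaller than $r$, so that (G) holds.

\subsection{Hyperbolicity}

Consider a lifted orbit of the kicked flow in $K$. A crossing is an {\it active junction} if its branch comes from $O$. It is a {\it passive junction} if it is not active and lies within $r$ of an inactive center. Every visit to $U$ is a junction, and every junction is within $4r$ of $U$. The junctions cut the orbit into {\it blocks}. At a junction, the forward list of the relevant center contains the direction $s$ of the next block, or of an initial part of it of duration at least $T$, up to an error tending to $0$ with $r$. The same holds for the direction $u$ of the previous block. We denote these two listed directions by $s$ and $u$.

Now let $V\to K_*$ and $r\to0$. Let $\cX$ be the compact invariant space of all limits of lifted orbits, together with their junctions, lists and matrices $DP$. An element of $\cX$ lies over an orbit of $X$ in $K_*$. Its junctions include all visits to $U$, and they lie in $\overline U$. At a passive junction $DP=I$ and $|u\wedge s|\geq\theta_0$. At an active one \eqref{eq.rot} holds. If the orbit avoids $\partial U$, then each list has a single element, so $|u\wedge s|\leq\theta_0$ at every active junction.

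\begin{lem}\label{limit hyp}
The derivative cocycle over $\cX$ is uniformly hyperbolic. At each junction, $E^u$ before the kick is within $\theta_0/4$ of $u$, and $E^s$ after the kick is within $\theta_0/4$ of $s$.
\end{lem}

\begin{proof}
Suppose a vector arrives at a junction within $\theta_0/5$ of $u$. After the kick it satisfies the hypothesis of \eqref{eq.aval} for the next block. So it arrives at the next junction within $\theta_0/5$ of the new $u$, and it has grown by at least the square root of the norm of the block. This norm is greater than $B$, and is exponentially large for long blocks. Partial blocks at the ends of a segment either have bounded duration or can be treated in the same way. Hence the normalized derivatives grow at a uniform exponential rate, and the cocycle is dominated \cite{BG}. The same cones locate $E^u$ and $E^s$.

It remains to show that every ergodic measure $\nu$ on $\cX$ has exponents $\chi^-<0<\chi^+$. Let $\mu$ be its projection to $K_*$, and let $\omega$ be the frequency of active junctions.

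Suppose that $\omega=0$. Then the support of $\nu$ has no active junctions, so $\Psi^t$ is dominated on the support of $\mu$. We recall the theorem of \cite{ARH}: for a $C^2$ flow, a compact invariant set without singularities, on which $\Psi^t$ is dominated and all closed orbits are hyperbolic saddles, is the union of a hyperbolic set and finitely many normally hyperbolic irrational tori. There are no such tori in $K_*$, so $\mu$ is hyperbolic.

Suppose that $\omega>0$. By (a) and recurrence, almost every orbit avoids $\partial U$. Let $L_i$ be the products of $A$ between consecutive active junctions, and let $\ell$ be the average of $\sum\log\|L_i\|$ per unit time. Apply \eqref{eq.aval} across the passive junctions. This shows that $s(L_i)$ and $u(L_i)$ are within $\theta_0/2$ of the listed directions at the two ends. Hence
$$
\|L_{i+1}L_i\|\leq 3\theta_0\|L_{i+1}\|\,\|L_i\| .
$$
So the top exponent of $A$ is at most $\ell+\frac\omega2\log(3\theta_0)$. On the other hand, by \eqref{eq.rot}, the kick followed by $L_i$ stretches $E^u$ by at least $\frac\theta4\|L_i\|$. So the top exponent of the product of the matrices $A$ and $DP$ is at least $\ell+\omega\log(\theta/4)$. By the choice of $\theta_0$, the second bound exceeds the first by more than $\omega$. Since $|\log\det DP|\leq3\epsilon$, we get
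$$
\chi^+\geq\lambda^++\omega>0
\qquad\text{and}\qquad
\chi^-\leq\lambda^--(1-3\epsilon)\omega<0. \qedhere
$$
\end{proof}

\begin{lem}\label{small angle}
If an element of $\cX$ has an active junction, then somewhere along it the angle between $E^u$ and $E^s$ is less than $10\epsilon$.
\end{lem}

\begin{proof}
Suppose that all angles are at least $10\epsilon$, and that $t_0=0$ is an active junction. Let $s(A^\tau)$ belong to its forward list. We claim that it is within $2\epsilon$ of $E^s$, taken after the kick.

Let $t_1<\dots<t_k$ be the active junctions in $(0,\tau)$. They cut $A^\tau$ into factors $L_0,\dots,L_k$, each of norm greater than $B$. The factor $L_k$ cannot send both $E^u$ and $E^s$ to within $\theta_0^2$ of $u(L_k)$. So by \eqref{eq.aval}, one of these two lines is within $\theta_0$ of $s(L_k)$ just after the kick at time $t_k$.

If $k=0$, this line is not $E^u$, by \eqref{eq.rot}, and the claim follows. Let $k\geq1$. For $i<k$, the directions $s(L_i)$ and $u(L_i)$ are within $\theta_0$ of $E^s$ and $E^u$ at the two ends. If $s(L_k)$ is within $\theta_0$ of $E^s$, then it is far from $u(L_{k-1})$, because the angle at $t_k$ is large. If it is within $\theta_0$ of $E^u$, then it is at least $\theta/2$ away from $u(L_{k-1})$, by \eqref{eq.rot} with $v=v'=u$. Thus $|u(L_{i-1})\wedge s(L_i)|\geq\theta_0$ for all $1\leq i\leq k$. By \eqref{eq.aval}, the direction $s(A^\tau)$ is within $\theta_0$ of $s(L_0)$, and the claim follows.

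Symmetrically, the backward list is within $2\epsilon$ of $E^u$. Then no pair from the two lists has angle at most $\theta_0$, which contradicts the activity of the center.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tang}]
Uniform hyperbolicity is an open condition which can be checked on segments of bounded duration. So Lemmas~\ref{limit hyp} and~\ref{small angle} give (H) and the first part of (S), once $V$ is close to $K_*$ and $r$ is small.

Let $x\in K$ lie on an edge of $p_a$. Replace the branch at $x$ by one coming from $\{p_a>0\}$. This changes neither $E^u$ before the kick nor $E^s$ after it, and it makes $x$ a junction. So these two lines are close to directions in the lists of $a$. The edge makes an angle at least $\kappa_1\gg\epsilon$ with those directions, which gives (T).

Finally, suppose that $W^u(p)\subset K\setminus O$. By (T), a dense subset of $W^u(p)$ consists of orbits that avoid $\Sigma$, and these are not kicked. So the closure of $W^u(p)$ is a hyperbolic attractor of $X$ itself. There are countably many such attractors. Each one persists, and can be moved by conjugating $X$. Hence for a generic perturbation of $X$, none of them meets $\Sigma\subset\overline O$ without meeting $O$. The same applies to repellers.
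\end{proof}

\section{Unstable Arcs}\label{sec.arcs}

In this section we study how unstable arcs grow in a piecewise hyperbolic flow. We prove Proposition~\ref{gaps}, and then show that under (E) every unstable arc contains a point which escapes to $W^+$ with a definite margin.

By the robustness of hyperbolicity, (H) and (T) also hold for derivatives read along sufficiently fine chains near $K$, and for all kicks $\psi\circ P$ with $\psi$ $C^1$-close to $\id$. Let $\cC$ be the open set of unstable directions obtained in this way, and take $V$ close to $K$. Near $V$, the set $\cC$ is invariant under all branches, and it is uniformly transverse to the edges. Its vectors satisfy $|Lv|\geq c\|L\||v|$ for the derivative $L$ along any segment. A {\it $u$-arc} is a $C^1$ arc, transverse to the flow, whose normal projection is tangent to $\cC$. Short $u$-arcs are uniformly Lipschitz graphs.

\subsection{Avoiding the edges}

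\begin{lem}\label{step}
There is a constant $C_1$ with the following property. For every large $n$ there exist $\delta,\gamma>0$ such that any $u$-arc of length $\ell\leq\delta$ which stays near $V$ for time $n$ contains a subarc $\Gamma$ for which:
\begin{enumerate}[(a)]
\item $\Gamma$ has length at least $\ell/C_1$, and stays at distance at least $\gamma\ell$ from $\Sigma$ for time $n$;
\item the image of $\Gamma$ at time $n$ has length at least $\|L\|\ell/C_1$, where $L$ is the derivative along any orbit of $\Gamma$.
\end{enumerate}
This remains true for $\psi\circ P$, if $\psi$ is close to $\id$ depending on $n$.
\end{lem}

\begin{proof}
By (G) and compactness, if $\delta$ is small then the arc comes near $\Sigma$ at no more than two crossings before time $n$. At such a crossing it is near boundedly many edges. By transversality, the signed distance to each of them is monotone along the arc, with speed bounded below. So a fixed fraction of the arc forms a subarc whose distance from $\Sigma$ is comparable to its length. Keep this subarc. Between these crossings the holonomy is smooth, and its derivative is almost constant along the arc. There the stretching factor is comparable to the norm of the derivative. We lose a bounded factor at most three times.
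\end{proof}

Fix $n$ large, and decrease $\lambda$ so that $\|L\|/C_1\geq\lambda^n$. Apply the lemma repeatedly, and shorten the arc to length $\delta$ whenever it becomes longer. As long as the arcs stay near $V$, we obtain nested subarcs whose distance from $\Sigma$ at time $t$ is at least
\begin{equation}\label{eq.margin}
\gamma\min(1,\ell\lambda^t),
\end{equation}
after decreasing $\gamma$.

Let $K_\gamma$ be the set of points of $K$ whose orbit stays at distance at least $\gamma$ from $\Sigma$. It is a hyperbolic set of a smooth flow, so the classical theory applies to it. For regular closed orbits, write $p\to q$ if some orbit avoiding $\Sigma$ goes from $p$ to $q$. By (H) such connections are transverse, so the relation is transitive. We say that $p$ is {\it trapped} if $W^u(p)\subset K$. A trapped orbit $p$ is {\it terminal} if $p\to q$ implies $q\to p$.

\begin{lem}\label{finite}
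There is a finite family $\cF$ of regular closed orbits with the following property. Any $u$-arc whose future stays in $V$ contains a point whose forward orbit avoids $\Sigma$ and converges to a terminal member of $\cF$.
\end{lem}

\begin{proof}
The construction above gives a point whose forward orbit avoids $\Sigma$ and accumulates only on $K_\gamma$. Eventually the arc has a definite size around this orbit. The limit set contains a recurrent point. By the closing lemma and compactness, there is a finite family $\cF$ of regular closed orbits such that every recurrent point of $K_\gamma$ is very close to one of them. So the arc crosses the local stable manifold of some $p\in\cF$. By the inclination lemma, $p$ is trapped. Applying this to arcs in $W^u(p)$, we see that every trapped orbit leads to a trapped member of $\cF$. Since $\cF$ is finite, it leads to a terminal one.
\end{proof}

\begin{lem}\label{dissip}
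Assume {\rm (S)}, and let $p$ be terminal. If the closure of $W^u(p)$ avoids $\Sigma$, then it is a hyperbolic attractor. Otherwise, for every $\eta>0$ there are regular closed orbits $q$ with $p\to q$ and with arbitrarily large period $\tau$, such that:
\begin{enumerate}[(a)]
\item the angle between $E^u$ and $E^s$ is at most $C\epsilon$ at some crossing of $\cS'$;
\item the determinant of the return map is at most $e^{\eta\tau}$ in absolute value.
\end{enumerate}
\end{lem}

\begin{proof}
In the first case the closure is a hyperbolic set which contains its unstable manifolds, so it is an attractor.

In the second case $W^u(p)$ meets $O$. The points of $W^u(p)$ whose past avoids $\Sigma$ are dense in it, by (T). Since $p$ is terminal, Lemma~\ref{finite} gives a homoclinic orbit of $p$ which passes through $O$ and avoids $\Sigma$. By (S), the angle is less than $20\epsilon$ somewhere along it.

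Next take a short arc in $W^u(p)$ whose past avoids $\Sigma$. Apply Lemma~\ref{step} to it, cut the image into arcs of length between $\delta/2$ and $\delta$, and repeat with all of them. The distortion along the surviving arcs is bounded, so the points which survive $k$ steps have total length at least $C_2^{-k}$, with $C_2$ independent of $n$. Let $Z$ be the closure of the orbits which survive forever. This is a hyperbolic set disjoint from $\Sigma$. Choose one point of $Z$ in each surviving arc. A fixed fraction of these points, by weight, forms a separated set, and the length of each arc is comparable to the inverse of the unstable Jacobian $J^u$. Hence the pressure of $-\log J^u$ on $Z$ is at least $-(\log C_2)/(n-1)$.

For large $n$, the variational principle gives an ergodic measure on $Z$ whose entropy is at least $\chi^+-\eta/4$. By Ruelle's inequality for the reversed flow, the entropy is at most $-\chi^-$. So $\chi^++\chi^-\leq\eta/4$. Approximate this measure by a regular closed orbit $q_0$. The arcs of $W^u(p)$ through the surviving orbits have a definite size, so $p\to q_0$, and hence $q_0\to p$. There is therefore a horseshoe, disjoint from $\Sigma$, which contains $q_0$ and the homoclinic orbit found above. Take for $q$ a closed orbit in it which follows that homoclinic orbit once, and spends almost all of its time near $q_0$.
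\end{proof}

\subsection{Creating sinks and sources}

\begin{proof}[Proof of Proposition \ref{gaps}]
Discard the finitely many hyperbolic attractors given by Lemma~\ref{dissip} for terminal members of $\cF$. Do the same for the reversed flow. For each remaining terminal member $p$, choose an orbit $q$ as in Lemma~\ref{dissip}, with $\eta$ small relative to the robustness of (H) and with $\tau$ large. By Lemma~\ref{finite}, every $u$-arc whose future stays in $V$ eventually crosses the local stable manifold of one of the orbits $q$.

At each crossing of $q$ with $\cS'$, compose the kick with a local contraction by the factor $e^{-2\eta}$, supported in a tiny disc. The determinant of the return map is now at most $e^{-\eta\tau}$. The angle $\vartheta\leq C\epsilon$ is unchanged, and it is bounded below independently of $\tau$. So we can add the kick of Lemma~\ref{model}, at a much smaller scale $w$. Discard the resulting sink. Perform the symmetric construction for the reversed flow, using other closed orbits, and restore (G) by a tiny perturbation of $X$. We consider these systems as $w$ and all the supports tend to $0$.

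We first check that (H) and (T) hold with constants independent of $w$. An orbit of the new set $K$ is a fine chain of the old system. Its derivatives are close to the old ones, except during {\it runs} of consecutive visits to the support of a kick from Lemma~\ref{model}. Each run is preceded and followed by a stay near $q$ whose duration tends to infinity. So the unstable vector enters the run close to $E^u(q)$. By Lemma~\ref{model}, it remains in a cone transverse to $E^s(q)$, and it is realigned with $E^u(q)$ during the following stay. Compared with the orbit $q$, its growth is reduced by at most a factor $2$ per period and a bounded factor per run. The determinant changes by at most a factor $2$ per period. Runs near the new sources satisfy the symmetric estimates. Since $\tau$ is large and the runs are far apart, (H) follows. The runs are also far in time from the crossings of $\Sigma$, which gives (T).

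Suppose that (E) fails for arbitrarily small $w$, say because an unstable manifold lies in $K$. For arcs of this manifold, Lemma~\ref{step}(a) and the growth by $\lambda^n$ hold uniformly in $w$. Indeed, they only use the constants in (H) and (T), and the bound of two near visits to $\Sigma$ in time $n$. We obtain arcs $\Gamma_w\subset K$ of length $\delta$ which, for an arbitrarily long time in the past, shrink exponentially and stay $\gamma$-away from $\Sigma$. Their diameters are bounded below. This is because at some moment within time $\tau$ they are uniformly transverse to a fixed direction, by the cone estimates above.

A limit of the $\Gamma_w$ is thus a nondegenerate arc in a local unstable manifold of the old set $K_\gamma$, and its future stays in $V$. It eventually crosses the local stable manifold of some $q$. By Lemma~\ref{model}(a), for small $w$ the corresponding image of $\Gamma_w$ meets the basin of a discarded sink. This is a contradiction.
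\end{proof}

\subsection{Quantitative escape}

\begin{lem}[Escape]\label{escape}
Assume {\rm (E)}. There exists $\lambda>1$ such that for every $\kappa>0$ there are $\gamma>0$ and a $C^1$-neighborhood $\cN$ of $\id$ with the following property. Consider the kick $\psi\circ P$ with $\psi\in\cN$. Every $u$-arc in $V$ of length $\ell\leq\gamma$ contains a point $y$ such that any $\gamma\ell^{1+\kappa}$-chain starting within $\gamma\ell^{1+\kappa}$ of $y$ enters $W^+$. Until then, its distance from $\Sigma$ at time $t$ is at least $\gamma\min(1,\ell\lambda^t)$.
\end{lem}

\begin{proof}
Iterate Lemma~\ref{step}, with $n$ to be chosen. If the arc moves a definite distance away from $V$, then it is well inside $W^+$, and we stop. Otherwise it reaches length $\delta$ after at most $|\log\ell|/(n\log\lambda)+1$ steps.

We claim that a bounded additional time then suffices. By (E) and Lemma~\ref{finite}, every short local unstable manifold of $K_\gamma$ meets the basin of $W^+$. By (T), it contains a point which enters $W^+$ before meeting $\Sigma$. By compactness of $K_\gamma$, the entry time and the distance from $\Sigma$ can be taken uniform. Now continue the iteration of Lemma~\ref{step}. If $\cN$ is small, then after a bounded time either we have stopped, or the arc contains a piece very close to such a local unstable manifold. This proves the claim, and gives a point $y$ satisfying \eqref{eq.margin}.

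Finally, consider an $m$-chain starting within $m$ of $y$. Let $d_k$ be its distance from the orbit of $y$ after $k$ steps, and let $\ell_k$ be the length of the arc. As long as $d_k/\ell_k$ is small, the chain does not cross an edge relative to this orbit. Therefore
$$
d_{k+1}\leq2\|L\|\,(d_k+C(n)m),
\qquad\text{while}\qquad
\ell_{k+1}\geq\|L\|\ell_k/C_1 .
$$
Hence $d_k/\ell_k\leq C'(n)(2C_1)^k m/\ell$ during the growth phase. Choose $n$ so large that $\log(2C_1)\leq\kappa n\log\lambda$. Then $(2C_1)^k\leq2C_1\ell^{-\kappa}$, so this ratio is as small as we like when $m=\gamma\ell^{1+\kappa}$ and $\gamma$ is small. The last phase has bounded duration and costs only a constant factor.
\end{proof}

\section{Removing the Corners}\label{sec.corner}

In this section we prove Proposition~\ref{corner}. We first make $\Sigma$ non-recurrent at an exponential scale. Then we use the resulting long free time to send most of $\Sigma$ to $W^+$, leaving out only points which come from $W^-$.

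Fix $\eta>0$, small enough that kicks which are $C\eta$-close to $\id$ preserve (H). Let $\lambda$ be given by Lemma~\ref{escape} for both time directions. Let $\Lambda>\max(10,\lambda)$ be such that, for all nearby kicks, holonomies of duration $t$ are $\Lambda^{t+1}$-Lipschitz. Define $\alpha,\beta\in(0,1)$ and $a_0$ by
$$
\Lambda^{110\alpha}=\lambda^{1/4},\qquad \Lambda^{10\beta}=\lambda^{1/2},\qquad a_0:=1000/\alpha .
$$
Choose $\kappa\in(0,1/10)$ such that
\begin{equation}\label{eq.kappa}
3\kappa a_0\log\Lambda<\eta\beta/2 .
\end{equation}
Let $\gamma$ and $\cN$ be given by Lemma~\ref{escape}, with $\cN$ as small as we like. Finally, let $j_0$ be large. We continue to write $P$ for the current kick.

\subsection{Slow recurrence}

We say that $(N_{j,m})$ holds if no $m$-chain contained in $V$ has two crossings within $m$ of $\Sigma$ that are at most $j$ apart in time. Here chains are infinite in both directions.

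\begin{lem}\label{base}
After composing $P$ with a smooth diffeomorphism arbitrarily close to $\id$, the property $(N_{j_0,m_0})$ holds for some $m_0>0$. Moreover, the $m_0$-chains in $V$ keep a fixed distance from the vertices.
\end{lem}

\begin{proof}
By (G), finitely many orbits contain a vertex or two visits to $\Sigma$ at most $j_0+1$ apart. For each such orbit in $K$, let $z$ be its last visit to $\Sigma$. Take a short straight $u$-arc of length $\ell$ through $P(z)$, and let $y$ be its point given by Lemma~\ref{escape}. Move $P(z)$ to $y$ by a diffeomorphism supported in a disc of radius $\ell/\eta'$, where $\eta'$ is fixed and small.

For small $\ell$, the forward orbit of $y$ avoids all these supports. Up to any bounded time this holds because the future of $z$ avoids $\Sigma$. Afterwards it holds because $\gamma\lambda^t\gg1/\eta'$. So $y$ still enters $W^+$. For the same reason as at bounded times, no new segment of duration at most $j_0+1$ joins $\Sigma$ to $\Sigma$. Thus $K$ contains no vertex and no such segment. The lemma follows by compactness.
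\end{proof}

We take $m_0$ much smaller than the distance from these chains to the vertices.

\begin{lem}\label{along}
Assume $(N_{j,m})$ with $j\geq j_0$ and $m\leq m_0$, and set $\rho:=m\Lambda^{-10j}$. Let $I\subset\Sigma$ be an arc of length $\ell\leq\rho$, within $10\rho$ of a $\rho$-chain contained in $V$. Then $I$ contains a point $y$ such that any $\ell^{1+2\kappa}$-chain starting within $\ell^{1+2\kappa}$ of $y$ enters $W^+$. Until then, all its later crossings are at distance more than $\ell\lambda^{3j/4}$ from $\Sigma$. The symmetric statement holds for the past and $W^-$.
\end{lem}

\begin{proof}
Up to time $j-1$, such a chain stays within $m/2$ of the given one, so it stays $m/2$ away from $\Sigma$. By (T), the image of $I$ becomes a $u$-arc after a bounded time. Apply Lemma~\ref{escape} to it. The constants are absorbed by the factors $\ell^\kappa$ and $\lambda^{j/4}$, since $j_0$ is large.
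\end{proof}

\begin{lem}\label{induct}
Assume $(N_{j,m})$ as above, and set $r:=\rho\lambda^{-j/2}$. There is a diffeomorphism $\psi$ such that $\psi\circ P$ satisfies $(N_{3j/2,\,m'})$, where $m':=\rho^{5/4}\Lambda^{-10j}$. Moreover, $\psi$ preserves $P(\Sigma)$, and
$$
\|\psi-\id\|_{C^i}\leq Cr\rho^{-i}\qquad\text{for }\ i=0,1,2 .
$$
\end{lem}

\begin{proof}
Let $Y$ be the set of points $z\in\Sigma$ which are within $\rho$ of a $\rho$-chain in $V$, and whose backward orbit meets $\Sigma$ at a time between $j-1$ and $3j/2+1$.

Distinct points of $Y$ are more than $10\Lambda\rho$ apart. Indeed, suppose that $z,z'\in Y$ are closer. Their backward orbits follow one chain to within $m/2$. By $(N_{j,m})$, their earlier visits to $\Sigma$ correspond to the same crossing of this chain, and the chain stays $m$ away from $\Sigma$ in between. So $z$ and $z'$ lie on the image of one short arc in an edge. This image is a short $u$-arc, and it meets $\Sigma$ only once.

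For $z\in Y$, let $y_z$ be the point given by Lemma~\ref{along} in the arc of $\Sigma$ of length $r$ centered at $z$. Let $\psi$ be supported in the $\rho$-discs about the points $P(z)$, and let it slide $P(z)$ to $P(y_z)$ along the smooth curve $P(\Sigma)$. This can be done with the stated bounds.

Suppose that an $m'$-chain in $V$ for $\psi\circ P$ has two crossings within $m'$ of $\Sigma$, at most $3j/2$ apart. It is a $\rho$-chain for $P$. By $(N_{j,m})$, the two crossings are more than $j$ apart, and all crossings between them are $m$ away from $\Sigma$. So between them it is an $m'$-chain for $P$. It starts within $\Lambda^2 m'$ of $P(\Sigma)$, because $\psi$ preserves this curve. It therefore arrives within $m'\Lambda^{3j}$ of the image of an arc of $\Sigma$. That image is a $u$-arc, transverse to $\Sigma$. Hence the second crossing is within $m'\Lambda^{4j}$ of a point $z\in Y$.

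After the kick, the chain is within $m'\Lambda^{5j}\ll r^{1+2\kappa}$ of $P(y_z)$. From then on it is an $m'$-chain for $P$, as long as it stays $\Lambda\rho$ away from $\Sigma$. Lemma~\ref{along} guarantees that it does, since $r\lambda^{3j/4}=\rho\lambda^{j/4}$. So it enters $W^+$, which is a contradiction.
\end{proof}

Apply Lemma~\ref{induct} repeatedly, starting from Lemma~\ref{base}. If $m=\Lambda^{-xj}$ at one stage, then $x$ becomes $5x/6+15$ at the next. So $x\to90$, and eventually
$$
m\geq\Lambda^{-100j}\qquad\text{and}\qquad\rho\geq\Lambda^{-110j}.
$$
The $C^1$-sizes $C\lambda^{-j/2}$ are summable, so the composed diffeomorphism stays in $\cN$. The $C^{1+\alpha}$-sizes $Cr\rho^{-1-\alpha}$ are eventually at most $C\lambda^{-j/4}$. So the kicks are uniformly $C^{1+\alpha}$ on the components of $\cS\setminus\Sigma$. We stop at a very large value of $j$.

\subsection{The staircase}

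\begin{proof}[Proof of Proposition \ref{corner}]
Set
$$
k:=\lfloor\beta j\rfloor,\qquad R:=\Lambda^{-a_0j},\qquad H:=\Lambda^{3k}R,\qquad\mu:=R^{1+3\kappa}.
$$
Let $\Sigma'$ be the set of points of $\Sigma$ that lie on an $R^{1/2}$-chain contained in $V$. The perturbation below has $C^0$-size less than $R^{1/2}$. So it is enough to remove $\Sigma'$ from $K$.

By Lemma~\ref{along} with $\ell=R^{1/4}$, every arc of $\Sigma$ of length $R^{1/4}$ near $\Sigma'$ contains a subarc of length $R^{1/3}$ disjoint from $\Sigma'$. Hence $\Sigma'$ is covered by arcs $I$ of length at most $3R^{1/4}$, whose mutual distances are at least $R^{1/3}/C$, and whose last $10R$ at each end avoid $\Sigma'$. Fix one of these arcs, and parameterize it by arclength $x$.

\medskip
\noindent{\it A map of $I$.} Cut $I$ into intervals of length about $R$. In their middle thirds, use Lemma~\ref{along} to choose alternately points which escape in the past and points which escape in the future. Let $g$ be a smooth increasing diffeomorphism of $I$ which is the identity near the ends and satisfies $|g-\id|\leq5R$. We require that every $x\in\Sigma'$ either lies within $\mu$ of a point of the first kind, or is mapped by $g$ to within $\mu$ of a point of the second kind. This is possible with slopes between $R^{3\kappa}/C$ and $CR^{-3\kappa}$. By \eqref{eq.kappa}, we can assume that $|\log g'|\leq\eta k$.

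Put $g_i:=(1-t_i)\id+t_ig$, where $t_0=0$, $t_k=1$, and $t_i/(1-t_i)$ increases geometrically from $e^{-2\eta k}$ to $e^{2\eta k}$ for $0<i<k$. The maps $f_i:=g_i\circ g_{i-1}^{-1}$ satisfy
$$
|f_i'-1|\leq C\eta,\qquad|f_i-\id|\leq5R,\qquad f_k\circ\dots\circ f_1=g .
$$

\medskip
\noindent{\it A tube over $I$.} Follow an orbit of $P(I)$ through its next $k$ crossings of $\cS'$. Let $\Pi_i$ be the holonomy to just after the $i$th of them. By (T), the tangent vector of $P(I)$ is expanded at the unstable rate. Let $e$ be the unit vector which $D\Pi_k$ maps to a normal of $\Pi_k(P(I))$. By domination, the images of these two vectors are uniformly transverse for all $i\leq k$. Consider the box
$$
\Phi(x,y):=P(x)+ye,\qquad x\in I,\quad|y|\leq H .
$$
Since $H\ll R^{1/3}$, the boxes of different arcs are disjoint. By $(N_{j,m})$, their orbits do not come near $\Sigma$ again before time $j-1$. So the sets $\Pi_i(\Phi(I\times[-H,H]))$, over all $i\leq k$ and all arcs $I$, are pairwise disjoint and avoid $P(\Sigma)$. By the $C^{1+\alpha}$-bound, the matrix $D(\Pi_i\circ\Phi)$ is constant on the box up to a relative error $C\Lambda^{10k}R^{\alpha/4}$, which tends to $0$.

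Let $\chi$ be a cut-off on $[-1,1]$ with $\chi(0)=1$. At the $i$th crossing, compose the kick with the conjugate by $\Pi_i\circ\Phi$ of
$$
(x,y)\longmapsto\big(x+\chi(y/H)(f_i(x)-x),\ y\big).
$$
Compute its derivative in the frame formed by the unit vectors along the images of the two axes. The diagonal part is within $C\eta$ of the identity. The off-diagonal entry is at most $C\Lambda^{2k}R/H$, which tends to $0$. So the total perturbation is $C\eta$-close to $\id$ in the $C^1$-topology. Its effect is that the new orbit of $x\in I$ coincides, after the $k$th crossing, with the old orbit of $g(x)$.

\medskip
\noindent{\it Conclusion.} An old orbit meets the support of the perturbation only if it passes through a box, and hence within $\Lambda^2 H$ of $\Sigma$. Note that $\Lambda^2H<R\lambda^{3j/4}$. Let $x\in\Sigma'$. If $x$ is within $\mu$ of a point of the first kind, then by Lemma~\ref{along} its old backward orbit avoids the support and enters $W^-$. Otherwise the old forward orbit of $g(x)$ avoids the support after leaving its own tube, and enters $W^+$. In both cases $x$ is not in the new set $K$.
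\end{proof}

This completes the proof of Theorem~\ref{local}, and of the Regular Class Theorem.

\section{Classes with Singularities}\label{sec.sing}

In this section we prove the Singular Class Theorem and deduce the Main Theorem. Write $C(\sigma)$ for the chain recurrence class of a singularity $\sigma$. We use the following known properties of a generic vector field in dimension three.
\begin{enumerate}[i)]
\item Singularities are hyperbolic with simple eigenvalues, and $X$ is a continuity point of the map $Y\mapsto C(\sigma_Y)$. (The latter follows from upper semicontinuity.)
\item If $\dim W^u(\sigma)=1$ and $C(\sigma)\neq\{\sigma\}$, then $C(\sigma)$ is Lyapunov stable, and each unstable separatrix of $\sigma$ is contained and dense in it \cite{GY}.
\item If $\Psi^t$ has a dominated splitting on the regular points of a chain recurrence class, then the class is singular hyperbolic \cite{CY}.
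\item A singular hyperbolic class as in ii) is an attractor, and in particular it is isolated \cite{MP}.
\end{enumerate}

\begin{prop}[Trapping a separatrix]\label{trap}
Let $X$ be generic, with $\dim W^u(\sigma)=1$, $\dv X(\sigma)<0$ and $C(\sigma)\neq\{\sigma\}$. Suppose that $\Psi^t$ has no dominated splitting on the regular points of $C(\sigma)$. Then $X$ is a $C^1$-limit of vector fields for which a separatrix of $\sigma$ enters a trapping region that does not contain $\sigma$.
\end{prop}

\begin{proof}
Fix a separatrix. By ii), it accumulates on a regular point of $W^s_{\mathrm{loc}}(\sigma)$. The connecting lemma \cite{H,WX} gives fields $Y_n\to X$ for which it is a homoclinic loop, and which agree with $X$ along longer and longer initial pieces of it. After arbitrarily small further perturbations which keep the loop, $Y_n$ is smooth, is linear in a chart around $\sigma$, and still has negative divergence at $\sigma$.

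Let $x$ be the unstable coordinate, positive on the separatrix. Take an entrance section with coordinates $(x,y)$ centered on the loop, and the exit section $\{x=1\}$, after rescaling the chart. Let $E$ be the passage map from the first section to the second, defined for $x>0$. Let $G$ be the holonomy back along the loop. By Franks' lemma, we can assume that $G$ is linear near the origin. For small $\rho$, a $C^1$-small perturbation replaces it by $G+(\rho,0)$. The separatrix then lands at $(\rho,0)$. We will arrange that the return map sends a rectangle
$$
Q:=\{|x-\rho|\leq\delta\rho,\ |y|\leq D\rho^\nu\}
$$
into its interior, where $\delta<1$ and $D$ are constants. The forward orbit of $Q$ then gives the required trapping region.

\medskip
\noindent{\it Real eigenvalues.} Let $-\nu'<-\nu<0$ be the stable eigenvalues divided by the unstable one. The divergence condition says that $\nu+\nu'>1$. We can assume that the loop is not in the strong stable manifold. Then it enters $\sigma$ tangent to the weak stable axis, and a small perturbation near $\sigma$ puts its end exactly on that axis. In the corresponding coordinates,
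$$
E(x,y)=(yx^{\nu'},\ x^\nu).
$$

Let $F_n$ be the line field along the loop obtained from the second axis of the exit section. Let $F'_n$ be the one obtained from the $y$-axis of the entrance section. We claim that, for suitable large $n$, a small perturbation of the derivative along the loop makes them equal.

We recall a standard fact (see \cite{BV}). For every $\epsilon>0$ there is $N$ such that an $\epsilon$-perturbation of the cocycle sends $F_n$ to $F_n'$, provided that at some point either their angle is less than $1/N$, or
$$
\|\Psi^N|_{F_n'}\|\geq\tfrac12\|\Psi^N|_{F_n}\| .
$$
Franks' lemma realizes this perturbation in a thin tube. If the claim failed, then for some $N$ neither case would occur for large $n$. In the limit we would get a uniformly dominated splitting along the separatrix of $X$. By ii), it would extend to all regular points of $C(\sigma)$, contrary to our hypothesis.

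Thus we can assume that $G$ maps the second axis to the $y$-axis. Take $\delta=1/2$. The image $(x',y')$ of a point of $Q$ satisfies
$$
|x'-\rho|\leq CD\rho^{\nu+\nu'}
\qquad\text{and}\qquad
|y'|\leq C\rho^\nu+CD\rho^{\nu+\nu'} .
$$
Taking $D=2C$ and $\rho$ small, we see that $Q$ is mapped into its interior.

\medskip
\noindent{\it Complex eigenvalues.} Identify the stable plane with $\mathbb C$, and take the entrance section in a half-plane bounded by the unstable axis. Then
$$
E(x,y)=(1+y)\,x^{\nu+i\omega},
$$
where $\omega\neq0$, and the divergence condition says that $2\nu>1$. We restrict to values of $\rho$ with $\rho^{i\omega}=1$. For small $\delta$, the curve
$$
J:=\{t^{\nu+i\omega}\ :\ |t-1|\leq\delta\}
$$
is an embedded arc which avoids $0$. Choose a compactly supported isotopy of $\mathbb C$, fixing a neighborhood of $0$, whose final map $h$ sends $J$ into the line $G^{-1}(\{x=0\})$.

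Along the local unstable manifold, the linear flow is conformal in the normal directions. Choose a fixed piece of this manifold, ending at the exit section, with a long duration $T$. Perform the isotopy along this piece, slowed down by the factor $T$, rescaled by $\rho^\nu$, and transported by the linear flow. By conformality, the $C^1$-size of this perturbation is $O(1/T)+o(1)$ as $\rho\to0$. It does not move the separatrix, and it replaces $E$ by $\rho^\nu h(\rho^{-\nu}E)$.

The set $E(Q)$ lies within $CD\rho^{2\nu}$ of $\rho^\nu J$. So the image $(x',y')$ of a point of $Q$ satisfies
$$
|x'-\rho|\leq CD\rho^{2\nu}
\qquad\text{and}\qquad
|y'|\leq C\rho^\nu+CD\rho^{2\nu}.
$$
Again $Q$ is mapped into its interior, for $D=2C$ and $\rho$ small.
\end{proof}

\begin{proof}[Proof of the Singular Class Theorem]
Reversing time if necessary, assume that $\dim W^u(\sigma)=1$ and $\dv X(\sigma)<0$. We can assume that $C(\sigma)\neq\{\sigma\}$. If this class is not singular hyperbolic, then Proposition~\ref{trap} applies, by iii). Its conclusion is an open condition, so it holds for generic fields $Y$ arbitrarily close to $X$. For these fields, the trapped separatrix is not in $C(\sigma_Y)$. So $C(\sigma_Y)=\{\sigma_Y\}$ by ii). This contradicts i).
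\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $X$ be generic and dissipative on $\Omega$. Classes without singularities are hyperbolic, by the Regular Class Theorem.

Let $\sigma\in\Omega$ be a singularity with $C(\sigma)\neq\{\sigma\}$. If $\dim W^s(\sigma)=1$, then by ii) applied to $-X$, this class has a backward invariant neighborhood inside $\Omega$. That is impossible, since the backward flow expands volume there. So $\dim W^u(\sigma)=1$, and $\sigma$ is favorable. By the Singular Class Theorem and iv), the class is a singular hyperbolic attractor.

Hyperbolic classes are isolated in the chain recurrent set, and so are these attractors. By compactness, $\Omega$ contains finitely many classes. Thus singular hyperbolicity in $\Omega$ is generic. It is also an open condition.
\end{proof}

\appendix

\section{Turning a Saddle into a Sink}

Let $F$ be a smooth local diffeomorphism of the plane with a saddle fixed point. Let $a$ and $b$ be its unstable and stable multipliers, with unit eigenvectors $e^u$ and $e^s$. Suppose that
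$$
|a|\geq10,\qquad\vartheta:=|e^u-e^s|\leq1/10,\qquad|ab|\leq10^{-4}\vartheta .
$$
Use coordinates $(u,s)$ which are tangent to $(e^u,e^s)$ and straighten the local invariant manifolds. Set $\zeta:=1/(100|a|)$.

\begin{lem}\label{model}
For small $w>0$, there is a diffeomorphism $h$, supported in a disc of radius $Cw/\vartheta$ and $C\vartheta$-close to $\id$ in the $C^1$-topology, with $\det Dh\in[1/2,2]$, such that $F\circ h$ has the following properties.
\begin{enumerate}[(a)]
\item It has a hyperbolic sink, whose basin contains arcs that converge to the local stable manifold of $F$ as $w\to0$.
\item It preserves the cone $|\delta s|\leq\zeta|\delta u|$ near the fixed point.
\item Along an orbit outside the basin, consider a run of consecutive visits to the support of $h$. For vectors in the cone, $|\delta u|$ is multiplied by at least $1/5$ at the first visit, and by at least $|a|/2$ at each of the others.
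\end{enumerate}
\end{lem}

\begin{proof}
Rescale by $w$. As $w\to0$, the map $F$ converges to $(u,s)\mapsto(au,bs)$. All the estimates below leave room for a small error, so we assume that $F$ is linear.

Choose an odd increasing diffeomorphism $\phi$ of $\mathbb R$ with $1/(4|a|)\leq\phi'\leq3$, such that:
\begin{itemize}
\item $\phi(t)=t/(4|a|)$ for $|t|\leq3/4$, and $\phi(1)\leq1/(2|a|)$;
\item $\phi'(t)\geq1$ for $|t|\geq1$, and $\phi(t)=t$ for $|t|\geq2$.
\end{itemize}
Let $\chi$ equal $1$ on $[-1,1]$, with support in $[-2,2]$ and $|\chi'|\leq2$. Define
$$
k(u,s):=\chi(\vartheta s)\big(\phi(u+s)-(u+s)\big),
\qquad
h(u,s):=(u+k,\ s-k).
$$
Then $|k|\leq1$, and $Dh-I=(e^u-e^s)\otimes dk$. The forms $d(u+s)$ and $\vartheta\,ds$ have bounded Euclidean norm, so $\|Dh-I\|\leq C\vartheta$. Also $|\det Dh-1|\leq2\vartheta$.

After a visit to the support we have $|s|\leq3|b|/\vartheta<\zeta/10$. Let
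$$
Q:=\{|u+s|\leq1,\ |s|\leq\zeta\}.
$$
On $Q$ the new $u$-coordinate is $a(\phi(u+s)-s)$, which is at most $0.51$ in absolute value. So $Q$ is mapped into its part where $|u+s|\leq3/4$. There the map is linear, and it contracts the norm $\max(|u|,10|a||s|)$. Hence $Q$ lies in the basin of a hyperbolic sink.

The preimages of the segment $\{u=0,\ |s|\leq\zeta\}$ stay in $\{|u|\leq2\}$, and their endpoints move off along the $s$-axis in opposite directions. In the original scale, they stay within $O(w)$ of the local stable manifold while they are in the chart. This proves (a).

For a vector in the cone, the image satisfies
$$
|\delta u'|\geq|a|\big(\min(1,\phi'(u+s))-3\zeta\big)|\delta u|\geq|\delta u|/5,
$$
and
$$
|\delta s'|\leq3|b||\delta u|\leq\zeta|\delta u'|/2 .
$$
This gives (b) and the first bound in (c). At the later visits we have $|s|<\zeta$. Since the orbit avoids $Q$, this forces $|u+s|>1$. Then $\phi'\geq1$, which gives the second bound.
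\end{proof}

\end{document}
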